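\documentclass[10pt]{amsart}
\usepackage{fullpage,amsmath,amsthm,amssymb}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\Q}{\mathbb Q}
\newcommand{\bD}{\mathbb D}
\newcommand{\bL}{\mathbf L}
\newcommand{\one}{\mathbf 1}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fm}{\mathfrak m}
\newcommand{\tg}{\widetilde{\mathfrak g}}
\newcommand{\dd}{\mathrm d}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\pdR}{\mathrm{pdR}}
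\newcommand{\st}{\mathrm{st}}
\newcommand{\cris}{\mathrm{cris}}
\newcommand{\cyc}{\mathrm{cyc}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\ad}{ad}

\begin{document}
\title{$\cL$-invariants, Fontaine operators, and an exact Colmez-Greenberg-Stevens formula}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be a finite extension of $\Q_p$. We prove a Colmez-Greenberg-Stevens formula for all deformations of all de Rham representations of $\Gal_K$, with no restriction on the dimension, the monodromy or the criticality, and with no partially de Rham hypothesis. The formula holds to all orders, and it is the only relation: it comes from an extension of Fontaine's classification to successive extensions of de Rham $B$-pairs. As an application, we obtain explicit equations for local Galois deformation rings at all de Rham points.
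\end{abstract}
\maketitle
\tableofcontents

\section*{Introduction}
Let $K$ be a finite extension of $\Q_p$ of degree $d$, with residue field of cardinality $q=p^f$. Let $E$ be a sufficiently large finite extension of $\Q_p$, and $\Sigma$ the set of embeddings of $K$ in $E$. Let $V$ be a family of representations of $\Gal_K$ over an affinoid $E$-algebra $R$, and $z$ an $E$-point of $R$, with maximal ideal $\fm_z$.

Suppose first that $V$ is trianguline of rank $2$ with parameter $(\delta_1,\delta_2)$, and that $V_z$ is semi-stable and not crystalline. Write $\Sigma=S_n\sqcup S_c$ for the partition into non-critical and critical embeddings, and $\cL_\sigma$ ($\sigma\in S_n$) for the Fontaine-Mazur $\cL$-invariants of $V_z$. Ding proved in \cite[Thm.~0.1]{Ding} that the form
\begin{equation}\label{eq:ding}
 \dd\log\big(\delta_1\delta_2^{-1}(p)\big)+\sum_{\sigma\in S_n}\cL_\sigma\,\dd\wt_\sigma(\delta_1\delta_2^{-1})
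\end{equation}
vanishes at $z$, provided that the \emph{whole family} is $\sigma$-de Rham for every $\sigma\in S_c$. He also showed that it need not vanish otherwise. In this paper we compute this form in general, and we find the complete formula in any dimension.

The missing term is given by Fontaine's nilpotent operator \cite{Fon}. If $V_z$ is de Rham, then $V/\fm_z^2$ is almost de Rham, and its Fontaine operator at $\sigma$ is zero modulo $\fm_z$. It therefore defines a matrix of differential forms
\[
 \nu_\sigma\in\End_E\big(D_{\dR}(V_z)_\sigma\big)\otimes_E\fm_z/\fm_z^2,
\]
which is zero when $V$ is $\sigma$-de Rham.

We begin with the case in which the answer is most explicit. Let $V$ have any rank $n$. Suppose that $V_z$ is semi-stable, and that $\varphi^f$ has distinct eigenvalues $\alpha_1,\dots,\alpha_n\in E$ on $D_{\st}(V_z)$. Suppose that $V$ is \emph{$B_e$-trianguline at $z$}: there are continuous characters $\delta_i:K^\times\to R^\times$ such that $B_e\otimes_{\Q_p}V/\fm_z^2$ has an increasing filtration whose graded pieces are the rank one objects over $R/\fm_z^2$ attached to $\delta_1,\dots,\delta_n$. This is weaker than being trianguline. Number the $\alpha_i$ in the order given by this filtration. We use the following notation.
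\begin{itemize}
\item A pair $i<j$ is \emph{special} if $\alpha_j=q\alpha_i$. Choose a basis of eigenvectors $e_i$ such that, for each special pair, the elementary matrix $T_{ij}:e_j\mapsto e_i$ satisfies $T_{ij}\varphi=p\varphi T_{ij}$. Then $N=\sum n_{ij}T_{ij}$, summed over the special pairs, with $n_{ij}\in E$.
\item For $\sigma\in\Sigma$, choose a unipotent upper triangular matrix $\bL_\sigma$ and integers $h_{\sigma,k}$ such that $\Fil^aD_{\dR}(V_z)_\sigma$ is spanned by the columns of $\bL_\sigma$ of index $k$ with $h_{\sigma,k}\geq a$. A pair $k<l$ is \emph{$\sigma$-critical} if $h_{\sigma,k}\geq h_{\sigma,l}$. Put $\theta_\sigma:=\bL_\sigma^{-1}\nu_\sigma\bL_\sigma$.
\end{itemize}

\begin{theorem}[cf. \S\ref{sec:first}]\label{thm:explicit}
The matrix $\theta_\sigma$ is upper triangular, its diagonal entries are the $\dd\wt_\sigma(\delta_k)$, and its other non-zero entries lie at $\sigma$-critical pairs. For every special pair $(i,j)$, we have at $z$
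\[
 n_{ij}\,\dd\log\big(\delta_i\delta_j^{-1}(p)\big)
 =\sum_{\sigma\in\Sigma}\ \sum_{i\leq k\leq l\leq j}(\bL_\sigma)_{ik}\,\theta_{\sigma,kl}\,(\bL_\sigma^{-1})_{lj}.
\]
There are no other relations: any values of the $\dd\log\delta_i(p)$ and the $\theta_\sigma$ satisfying these conditions are attained by a trianguline deformation of $V_z$ over $E[\epsilon]/\epsilon^2$.
\end{theorem}

\begin{corollary}[cf. \S\ref{sec:first}]\label{cor:two}
Suppose $n=2$ and $V_z$ is not crystalline, and take $e_1=Ne_2$. The value of the form \eqref{eq:ding} at $z$ is $\sum_{\sigma\in S_c}\nu_{\sigma,12}$.
\end{corollary}

Thus the hypothesis of \cite{Ding}, which forces all the matrices $\nu_\sigma$ with $\sigma\in S_c$ to vanish, can be replaced by a single linear condition that is necessary and sufficient. Thm.~\ref{thm:first} gives all the first order relations when $V_z$ is merely de Rham, with any Frobenius eigenvalues and any filtration in place of the triangulation.

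The first formula of this kind is due to Greenberg and Stevens \cite{GS}. In rank $2$ it was extended by Colmez \cite{Col}, Pottharst \cite{Pot} and Zhang \cite{Zhang}, before Ding treated critical embeddings. In higher rank there are formulas of Ding \cite{Ding2} (non-critical, with maximal monodromy), of Xie \cite{Xie} (for the pairs of indices at which his $\cL$-invariants are defined), of Breuil and Ding \cite{BD} (higher $\cL$-invariants, defined by cup products), and of He \cite{He1}, \cite{He3} (non-critical parabolic filtrations, and non-critical semi-stable representations of $\Gal_{\Q_p}$). All of these concern first derivatives.

Our main theorem shows that Thm.~\ref{thm:explicit} is the derivative of an exact equation. Fix a finite Galois extension $K'/K$. Let $\cC$ be the category of $B_e$-representations which are successive extensions of representations that become semi-stable over $K'$. Write $\varphi=\varphi_s\exp(U/d)$ for the Jordan decomposition of Frobenius on a $(\varphi,\Gal(K'/K))$-module. Fontaine's relation $N\varphi=p\varphi N$ amounts to the two relations $N\varphi_s=p\varphi_sN$ and $[U,N]=0$. We keep the first one, and replace the second by
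\begin{equation}\label{eq:star}\tag{$\star$}
 [U,N]=\sum_{\sigma\in\Sigma}\res_\sigma(\nu_\sigma).
\end{equation}
Here $\res_\sigma(\nu_\sigma)$ is the component of $\nu_\sigma$ that transforms like $N$ under $\varphi_s$ and $\Gal(K'/K)$. Let $\cM$ be the category of modules with jointly nilpotent operators $U$, $N$, $(\nu_\sigma)_\sigma$ satisfying \eqref{eq:star} (see Def.~\ref{def:M}).

\begin{theorem}[cf. Thm.~\ref{thm:main}]\label{thm:intro}
Fontaine's functor $D_{\st}^{K'}$ extends to an equivalence of tensor categories $\cC\xrightarrow{\sim}\cM$, under which the $\nu_\sigma$ are the Fontaine operators. On a deformation $\delta$ of the trivial character, $U$ acts by $\log\delta(p)$.
\end{theorem}

The category $\cC$ is stable under deformation to Artinian rings, so \eqref{eq:star} governs all the deformations of a de Rham representation.

\begin{corollary}[cf. Thm.~\ref{thm:def}, Cor.~\ref{cor:ring}]
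Up to formal variables, the framed deformation ring of any de Rham representation of $\Gal_K$ over $E$ is a completed local ring of the scheme of tuples $(U,N,(\nu_\sigma,\Fil_\sigma)_\sigma)$ such that $\nu_\sigma$ preserves the filtration $\Fil_\sigma$ and \eqref{eq:star} holds.
\end{corollary}

The use of the pairs $(\nu_\sigma,\Fil_\sigma)$ in deformation theory is due to Breuil, Hellmann and Schraen \cite{BHS}, who described the trianguline variety at points of integral weights with generic parameter. Their hypothesis excludes special pairs. For work on Steinberg points, see \cite{He2} and the references there.

To prove Thm.~\ref{thm:intro}, we show that $U$, $N$ and the $\nu_\sigma$ generate the unipotent radical of the Tannakian group of $\cC$, subject to one relation. Its quadratic part is found by evaluating on deformations of Tate curves, which is the reciprocity computation of \cite{GS}. The higher terms are then removed by successive changes of generators. This last device is borrowed from the classification of Demushkin groups \cite{Lab}, and the outcome is analogous to the quadratic singularities of Goldman and Millson \cite{GM}. The point here is that it can be carried out while preserving both Fontaine's functor and the Fontaine operators.

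The equivalence depends on choices, and we do not claim that it is canonical. The first order formulas are independent of these choices. Our results are local, and we do not address the local-global compatibility theorems of \cite{Ding}.

In \S\ref{sec:1} we introduce the two categories and compute their Euler characteristics. Thm.~\ref{thm:intro} is proved in \S\ref{sec:2}. The applications to families are in \S\ref{sec:3}.

\section{Almost de Rham $B$-pairs}\label{sec:1}
In this section, we define the categories $\cC$ and $\cM$. Fix a finite Galois extension $K'/K$, with maximal absolutely unramified subfield $K'_0$ of degree $f'$ over $\Q_p$. We assume that $E$ contains all the conjugates of $K'$. Write $E[\epsilon]$ for the dual numbers. The letter $A$ always denotes a local Artinian $E$-algebra with residue field $E$.

We normalize the valuation by $v(p)=1$, the logarithm by $\log p=0$, and the monodromy operator of $B_{\st}$ by $N(\log[p^\flat])=-1$. The Artin map takes uniformizers to geometric Frobenius elements, and we use it to identify continuous additive characters of $K^\times$ and of $\Gal_K$. Such a character can be written
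\[
 \psi=\psi(p)\,v+\sum_{\sigma\in\Sigma}\wt_\sigma(\psi)\,\sigma\circ\log .
\]
The weights of a multiplicative character are those of its logarithm near $1$.

\subsection{Preliminaries on $B$-pairs}\label{sec:prelim}
Put $B_e:=B_{\cris}^{\varphi=1}$. An $A$-$B$-pair $W=(W_e,W^+_{\dR})$ consists of a finite free $B_e\otimes_{\Q_p}A$-module with a continuous semi-linear action of $\Gal_K$, and a stable free $B_{\dR}^+\otimes_{\Q_p}A$-lattice in $W_{\dR}:=B_{\dR}\otimes_{B_e}W_e$ (\cite{Ber}, \cite{Nak2}). By a \emph{$B_e$-representation} we mean the first component of an $E$-$B$-pair, the morphisms being all equivariant $B_e\otimes_{\Q_p}E$-linear maps. We use the following known facts.

\smallskip
(P1) (\cite[\S2.1]{Ber}, \cite[Lem.~1.10]{Nak1}) The $B_e$-representations form a rigid abelian tensor category with $\End(\one)=E$. Kernels and cokernels are those of the underlying modules.

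\smallskip
(P2) (\cite[\S4]{Fon}, \cite[\S3.1, \S3.2]{BHS}) Let $B_{\pdR}:=B_{\dR}[\log t]$, with $g(\log t)=\log t+\log\chi_{\cyc}(g)$ and with the derivation $\nu:=-\partial/\partial\log t$. Write
$(B_{\pdR}\otimes_{B_e}W_e)^{\Gal_K}=\bigoplus_{\sigma\in\Sigma}D_{\pdR,\sigma}(W_e)$.
The endomorphism $\nu_\sigma$ of $D_{\pdR,\sigma}(W_e)$ induced by $\nu$ is the \emph{Fontaine operator}. One calls $W_e$ almost de Rham if $W_{\dR}$ is a successive extension of copies of $B_{\dR}$. On such objects, $D_{\pdR,\sigma}$ is an exact tensor functor to $E$-vector spaces which preserves ranks, and $\nu_\sigma$ is a nilpotent tensor derivation. It vanishes exactly when $W_e$ is $\sigma$-de Rham.

Stable $B_{\dR}^+\otimes_{\Q_p}E$-lattices in $W_{\dR}$ correspond bijectively to collections of $\nu_\sigma$-stable finite decreasing filtrations $\Fil_\sigma$ of the $D_{\pdR,\sigma}(W_e)$, compatibly with subobjects and quotients. When $A$ acts, the lattice is free over $B^+_{\dR}\otimes_{\Q_p}A$ if and only if the filtrations are $A$-stable with $A$-free graded pieces.

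\smallskip
(P3) (\cite[\S2.3]{Ber}, \cite[Thm.~1.18]{Nak1}) The $B_e$-representations that are semi-stable over $K'$ are stable under subquotients. The functor $D_{\st}^{K'}$ is an exact tensor equivalence from them to $(\varphi,N,\Gal(K'/K))$-modules over $K_0'\otimes_{\Q_p}E$. Every de Rham $B_e$-representation is potentially semi-stable.

\smallskip
(P4) (\cite[\S2]{Nak1}, \cite[\S5]{Nak2}; see \cite[\S1.2]{Ding}) For an $E$-$B$-pair $W$, let $H^i(W)$ be the Galois cohomology of the complex $W_e\oplus W_{\dR}^+\to W_{\dR}$. Then $H^1(W)$ classifies the extensions of the trivial $B$-pair by $W$, the space $H^2(W)$ is dual to $H^0(W^\vee(1))$, and $\sum_{i=0}^2(-1)^i\dim H^i(W)=-d\rk W$.

\begin{definition}
Let $\cC$ be the category of $B_e$-representations having a finite filtration whose graded pieces are semi-stable over $K'$. Let $\cC_{\dR}$ be the full subcategory of de Rham objects.
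\end{definition}

The category $\cC$ is stable under subquotients, extensions, tensor products and duals. Its objects are almost de Rham, so it is Tannakian, with fibre functors $D_{\pdR,\sigma}$. The objects of $\cC_{\dR}$ are exactly those that are semi-stable over $K'$. Indeed, such an object is potentially semi-stable, and the inertia group of $K'$ acts on its $D_{\mathrm{pst}}$ unipotently and through a finite quotient, hence trivially.

We need two standard examples.

\begin{lemma}\label{lem:char}
Let $\psi:K^\times\to E$ be a continuous additive character. On the representation $E[\epsilon](1+\epsilon\psi)$ we have $\nu_\sigma=\epsilon\wt_\sigma(\psi)$. If $\psi$ is unramified, then $\varphi^d$ acts on its $D_{\cris}$ by $1+\epsilon\psi(p)$.
\end{lemma}
\begin{proof}
The operator $\nu_\sigma$ depends linearly on $\psi$. It vanishes for $\psi=v$ and for $\psi=\tau\circ\log$ with $\tau\neq\sigma$, as these extensions are $\sigma$-de Rham \cite[\S1.3.1]{Ding}. For $\psi=\sum_\tau\tau\circ\log=\log\chi_{\cyc}$, the period $1-\epsilon\log t$ gives $\nu_\sigma=\epsilon$. In the unramified case, $\varphi^f$ acts by the value of the character at a uniformizer.
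\end{proof}

\begin{lemma}\label{lem:kummer}
For $a\in K^\times$, let $0\to E(1)\to V_a\to E\to0$ be the Kummer extension.

(1) $D_{\st}(V_a)$ has a basis $x_1,x_2$, where $x_1$ is the canonical basis of $D_{\st}(E(1))$, $\varphi x_2=x_2$ and $Nx_2=v(a)x_1$. The line $\Fil^0_\sigma$ is spanned by $x_2+\sigma(\log a)x_1$.

(2) If $\psi(a)=0$, then $V_a$ lifts to an extension of $E[\epsilon]$ by $E[\epsilon](\chi_{\cyc}(1+\epsilon\psi))$.
\end{lemma}
\begin{proof}
Let $y_1,y_2$ be a basis of $V_a$ with $gy_2=y_2+\kappa_a(g)y_1$, where $\kappa_a$ is the Kummer cocycle. The element $u=\log[a^\flat]$ of $B_{\st}$ satisfies $gu=u+\kappa_a(g)t$, $\varphi u=pu$, $Nu=-v(a)$ and $u-\log a\in tB_{\dR}^+$. For (1), take $x_1=t^{-1}y_1$ and $x_2=y_2-ux_1$. The obstruction in (2) is the cup product $\psi\cup\kappa_a$, which is $\pm\psi(a)$ by local class field theory.
\end{proof}

\subsection{Cohomology of $B_e$-representations}
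\begin{proposition}\label{prop:eulerC}
For $W_e\in\cC$, we have $\dim\Ext^1_{\cC}(\one,W_e)-\dim\Hom_{\cC}(\one,W_e)=d\rk W_e$.
\end{proposition}
\begin{proof}
Choose a stable lattice $W^+$, and put $W_m:=(W_e,t^{-m}W^+)$. We first check that
\[
 \Ext^1_{\cC}(\one,W_e)=\varinjlim_m H^1(W_m).
\]
Let $X_e$ be an extension of $\one$ by $W_e$, and $X^+$ a stable lattice in $X_{\dR}$. After multiplying each $\sigma$-component of $X^+$ by a power of $t$, we may assume that its image in the quotient is $B_{\dR}^+\otimes_{\Q_p}E$. For large $m$, the pair $(X_e,X^++t^{-m}W^+)$ is then an extension of the trivial $B$-pair by $W_m$. An isomorphism between two extensions in $\cC$ respects the lattices so obtained once $m$ is large enough. This gives the equality.

For large $m$, the quotient $t^{-m-1}W^+/t^{-m}W^+$ is a successive extension of modules $\mathbb C_p(i)$ with $i\neq0$. Its Galois cohomology vanishes by Tate's theorem, so the transition maps are eventually bijective. The Galois invariants of a $B_e$-representation are finite dimensional. Hence, for large $m$, we have $H^0(W_m)=W_e^{\Gal_K}$, and $H^0(W_m^\vee(1))=0$ because the lattices of the $W_m^\vee(1)$ decrease to $0$. We conclude by (P4).
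\end{proof}

\subsection{Modules with Fontaine operators}
Let $\cS$ be the category of $(\varphi,\Gal(K'/K))$-modules over $K_0'\otimes_{\Q_p}E$ on which the linear map $\varphi^{f'}$ is semi-simple. It is a Tannakian category, and it is semi-simple by Maschke's argument. For $M\in\cS$, let $M_\sigma$ be the $\sigma$-component of $(K'\otimes_{K'_0}M)^{\Gal(K'/K)}$. Each $M\mapsto M_\sigma$ is a fibre functor.

Put $\one(1):=D^{K'}_{\st}(E(1))$ and $M(1):=M\otimes\one(1)$. Using the canonical basis of $\one(1)$, we identify $\one(1)_\sigma$ with $E$, and $M(1)$ with the module $M$ equipped with $p^{-1}\varphi$. For $X\in\cS$, the projection onto the isotypic component $\Hom_{\cS}(\one(1),X)\otimes_E\one(1)$ induces a surjection
\[
 \res_\sigma:X_\sigma\longrightarrow\Hom_{\cS}(\one(1),X),
\]
functorial in $X$. For $X=M^\vee\otimes M$, this is a map $\End_E(M_\sigma)\to\Hom_{\cS}(M(1),M)$.

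\begin{definition}\label{def:M}
An object of $\cM$ is an object $M$ of $\cS$ together with
\[
 U\in\End_{\cS}(M),\qquad N\in\Hom_{\cS}(M(1),M),\qquad \nu_\sigma\in\End_E(M_\sigma)\quad(\sigma\in\Sigma)
\]
satisfying \eqref{eq:star}, such that $M$ has a finite filtration in $\cS$ which is stable under these operators and on whose graded pieces they vanish. Morphisms are the morphisms in $\cS$ that commute with the operators.
\end{definition}

We let the operators act on tensor products as derivations. Since $\res_\sigma$ is functorial, \eqref{eq:star} passes to subquotients, tensor products and duals. So $\cM$ is a rigid abelian tensor category.

The Frobenius of a $(\varphi,N,\Gal(K'/K))$-module can be written uniquely as $\varphi_s\exp(U/d)$, where $\varphi_s$ defines an object of $\cS$ and $U$ is a nilpotent endomorphism of that object: $(f'/d)U$ is the logarithm of the unipotent part of $\varphi^{f'}$. In this way, (P3) identifies $\cC_{\dR}$ with the objects of $\cM$ on which all the $\nu_\sigma$ vanish. We view $\cS$ as the subcategory of $\cC_{\dR}$ on which $U=N=0$.

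\begin{proposition}\label{prop:eulerM}
For $X\in\cM$, we have $\dim\Ext^1_{\cM}(\one,X)-\dim\Hom_{\cM}(\one,X)=d\rk X$.
\end{proposition}
\begin{proof}
An extension of $\one$ by $X$ splits in $\cS$. Given a splitting, it is determined by the off-diagonal parts $u$, $y$, $w_\sigma$ of $U$, $N$, $\nu_\sigma$, and these are subject only to the off-diagonal part of \eqref{eq:star}. Hence $\Hom_{\cM}(\one,X)$ and $\Ext^1_{\cM}(\one,X)$ are the groups $H^0$ and $H^1$ of the complex
\[
 \Hom_{\cS}(\one,X)\longrightarrow\Hom_{\cS}(\one,X)\oplus\Hom_{\cS}(\one(1),X)\oplus\bigoplus_\sigma X_\sigma
 \longrightarrow\Hom_{\cS}(\one(1),X),
\]
with maps $x\mapsto(Ux,Nx,(\nu_\sigma x)_\sigma)$ and $(u,y,(w_\sigma)_\sigma)\mapsto Uy-Nu-\sum_\sigma\res_\sigma(w_\sigma)$. The second map is surjective because $\res_\sigma$ is. Now count dimensions.
\end{proof}

\section{The exact Colmez-Greenberg-Stevens formula}\label{sec:2}
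In this section, we prove the following theorem.

\begin{theorem}\label{thm:main}
There exist an $E$-linear tensor equivalence $\bD:\cC\xrightarrow{\sim}\cM$ and isomorphisms of tensor functors $\iota_\sigma:D_{\pdR,\sigma}\xrightarrow{\sim}\bD(-)_\sigma$ with the following properties.
\begin{enumerate}
\item $\iota_\sigma$ carries the Fontaine operator to the operator $\nu_\sigma$ of Def.~\ref{def:M}.
\item On $\cC_{\dR}$, the functor $\bD$ is $D_{\st}^{K'}$, and $\iota_\sigma$ is the usual comparison isomorphism.
\item For every $A$ and every continuous additive character $\psi:K^\times\to\fm_A$, we have $U=\psi(p)$ and $\nu_\sigma=\wt_\sigma(\psi)$ on $\bD\big(B_e\otimes_{\Q_p}A(\exp\psi)\big)$.
\end{enumerate}
\end{theorem}

\begin{remark}
By (P2), the $E$-$B$-pairs $W$ with $W_e\in\cC$ are then classified by the objects of $\cM$ equipped with $\nu_\sigma$-stable filtrations $\Fil_\sigma$. For suitable $K'$ and $E$, this applies to any trianguline $B$-pair with integral weights, whether it is de Rham, partially de Rham, or neither.
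\end{remark}

\subsection{Tannakian groups}
Fix $\sigma_0\in\Sigma$, and put $\omega:=D_{\pdR,\sigma_0}$. The full subcategories $\cS\subset\cC_{\dR}\subset\cC$ are stable under subquotients. So their Tannakian groups with respect to $\omega$ are related by faithfully flat maps $G\to G_{\dR}\to H$ \cite[Prop.~2.21]{DM}. The group $H$ is pro-reductive. Let $\chi\neq1$ be the character by which it acts on $\omega(\one(1))$. For an $H$-module $X$, denote by $\pi_0:X\to X^H$ and $\pi:X\to X^\chi$ the projections onto the invariants and onto the $\chi$-isotypic part.

The description of $\cC_{\dR}$ above shows that $G_{\dR}=H\ltimes\mathbb G_a^2$. The Lie algebra of $\mathbb G_a^2$ has basis $U,N$, where $H$ fixes $U$ and acts on $N$ by $\chi$. Every simple object of $\cC$ lies in $\cS$, so the kernel of $G\to H$ is pro-unipotent. Let $\fu$ be its Lie algebra, and $\fu=\fu_1\supset\fu_2\supset\cdots$ its closed lower central series. It is an inverse limit of finite dimensional nilpotent Lie algebras. In particular it is linearly compact, and $\fu=\varprojlim\fu/\fu_m$. Let $\cK$ be the kernel of $G\to G_{\dR}$, and $\fk$ its Lie algebra. We have $\fu_2\subset\fk\subset\fu$.

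In characteristic zero, a torsor under a pro-unipotent group is trivial, and an extension of a pro-reductive group by a pro-unipotent group splits. For algebraic groups this is classical (see \cite{Mos} for the splitting). In general, one argues step by step along the lower central series. It is a countable tower, and its layers are products of finite dimensional vector groups, which can be taken stable under the pro-reductive group.

We may therefore fix a section $H\to G$ lifting $H\to G_{\dR}$. Restriction to $H$ gives an exact faithful tensor functor $M:\cC\to\cS$, and $H$ acts on $\fu$.

The fibre functors $X\mapsto X_\sigma$ of $\cS$ are all isomorphic. Indeed, an extension of $\sigma$ to $K'$ identifies $X_\sigma$ with one of the components of the $K'_0\otimes_{\Q_p}E$-module $X$, and $\varphi$ permutes these components transitively. Fix tensor isomorphisms $\gamma_\sigma:X_\sigma\xrightarrow{\sim}\omega(X)$, and let $\lambda_\sigma\in E^\times$ be the scalar given by $\gamma_\sigma$ for $X=\one(1)$. If we identify $\Hom_{\cS}(\one(1),X)$ with $\omega(X)^\chi$, then
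\begin{equation}\label{eq:res}
 \res_\sigma=\lambda_\sigma^{-1}\,\pi\circ\gamma_\sigma .
\end{equation}
On $\cC_{\dR}$, the comparison isomorphism followed by $\gamma_\sigma$ is a tensor isomorphism $D_{\pdR,\sigma}\xrightarrow{\sim}\omega$. Its extensions to $\cC$ form a torsor under $\cK$, so an extension exists.

\begin{definition}
A \emph{frame} consists of such an extension $j_\sigma:D_{\pdR,\sigma}\xrightarrow{\sim}\omega$ for each $\sigma$, and of lifts $U\in\fu^H$ and $N\in\fu^\chi$ of the basis $U,N$ of $\fu/\fk$.
\end{definition}

Fix a frame. Through $j_\sigma$, the Fontaine operator becomes a tensor derivation of $\omega$ that vanishes on $\cC_{\dR}$, that is, an element $\nu_\sigma\in\fk$. For $y\in\fk$, replacing $j_\sigma$ by $\exp(y)\circ j_\sigma$ replaces $\nu_\sigma$ by $\exp(\ad y)\nu_\sigma$. Put $\iota_\sigma:=\gamma_\sigma^{-1}j_\sigma$. Then $M(W_e)$ carries operators $U$, $N$, $\nu_\sigma$, which vanish on the graded pieces of a Jordan-H\"older filtration of $W_e$. Properties (1) and (2) of Thm.~\ref{thm:main} hold by construction. Put
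\[
 r_\sigma:=\lambda_\sigma^{-1}\pi(\nu_\sigma),\qquad \Delta:=\sum_{\sigma}r_\sigma-[U,N]\in\fu^\chi .
\]
By \eqref{eq:res}, the equation \eqref{eq:star} holds on all objects if $\Delta=0$. We look for a frame with this property.

\begin{lemma}\label{lem:gen}
The following hold for every frame.

(1) A continuous $H$-equivariant map from $\fu/\fu_2$ to a finite dimensional $H$-module which kills $U$, $N$ and all the $\nu_\sigma$ is zero. Hence $(\fu/\fu_2)^H$ is spanned by $U$ and the $\pi_0(\nu_\sigma)$, and no proper closed $H$-stable subalgebra of $\fu$ contains $U$, $N$ and all the $\nu_\sigma$.

(2) There are $c_\sigma\in E$, not all zero, such that $\sum_\sigma c_\sigma r_\sigma\in\fu_2$.
\end{lemma}
\begin{proof}
For $X\in\cS$, the space $\Ext^1_{\cC}(\one,X)$ is the space of continuous $H$-equivariant maps $g:\fu/\fu_2\to\omega(X)$. Here $g$ describes the action of $\fu$ on an $H$-invariant lift of $1$. If $g$ kills all the $\nu_\sigma$, the extension is de Rham, so $g$ factors through $\fu/\fk$. If $g$ also kills $U$ and $N$, it is zero. The rest of (1) follows by duality, and because a closed subalgebra surjecting onto $\fu/\fu_2$ equals $\fu$.

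By Prop.~\ref{prop:eulerC} for $\one(1)$, the space $(\fu/\fu_2)^\chi$ has dimension $d$. It surjects onto $(\fu/\fk)^\chi=EN$. The $d$ elements $r_\sigma$ lie in the kernel, which has dimension $d-1$. This gives (2).
\end{proof}

\begin{lemma}\label{lem:norm}
There is a frame for which Thm.~\ref{thm:main}(3) holds. This property is preserved if one changes $N$ and the $j_\sigma$, or adds to $U$ an element of $\fu_2^H$.
\end{lemma}
\begin{proof}
On $\omega(B_e\otimes A(\exp\psi))$, which is free of rank one over $A$, the group $H$ acts trivially and $\fu$ acts through the commutative algebra $A$. This proves the second assertion.

Take any frame, and first let $A=E[\epsilon]$. On the character $1+\epsilon\psi$, the element $U$ acts by $\epsilon u(\psi)$ for a linear form $u$. By Lem.~\ref{lem:char}, $u(\psi)-\psi(p)$ vanishes for unramified $\psi$, so it equals $\sum_\sigma t_\sigma\wt_\sigma(\psi)$ for some $t_\sigma\in E$. Replace $U$ by $U-\sum_\sigma t_\sigma\pi_0(\nu_\sigma)$. By Lem.~\ref{lem:char} again, property (3) now holds for $E[\epsilon]$.

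In general, the action of a fixed element of $\fu$ is a map $\Hom(K^\times,E)\otimes_E\fm_A\to\fm_A$. It is functorial in $A$, and it is additive because $\fu$ acts on tensor products by derivations. So it is a homomorphism of formal vector groups. In characteristic zero such a map is linear, hence determined by the case $A=E[\epsilon]$.
\end{proof}

We call a frame \emph{normalized} if it satisfies Thm.~\ref{thm:main}(3).

\subsection{The quadratic term}
\begin{lemma}\label{lem:comm}
Fix a frame and $m\geq1$. Every element of $\fu_{m+1}^\chi$ is congruent modulo $\fu_{m+2}$ to an element
\begin{equation}\label{eq:comm}
 [x,N]+[U,y]+\sum_\sigma\pi[y_\sigma,\nu_\sigma],\qquad x\in\fu_m^H,\quad y\in\fu_m^\chi,\quad y_\sigma\in\fu_m .
\end{equation}
\end{lemma}
\begin{proof}
By linear compactness, these elements form a closed subspace of $\fu_{m+1}^\chi/\fu_{m+2}^\chi$. Let $\ell$ be a continuous linear form vanishing on it. Consider the pairing $\beta(w,w'):=\ell(\pi[w,w'])$ on $\fu_m\times\fu$. It is $H$-equivariant with values in $\chi$, so its right kernel is an open $H$-submodule of $\fu$. This kernel contains $\fu_2$ and the $\nu_\sigma$. It also contains $N$ and $U$, since
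\begin{equation}\label{eq:proj}
 \pi[w,N]=[\pi_0(w),N],\qquad \pi[U,w]=[U,\pi(w)].
\end{equation}
By Lem.~\ref{lem:gen}(1), $\beta=0$. As $[\fu_m,\fu]$ is dense in $\fu_{m+1}$, we get $\ell=0$.
\end{proof}

\begin{proposition}\label{prop:quad}
For a normalized frame, there are $y\in\fk^\chi$ and $y_\sigma\in\fk$ such that
\[
 \Delta\equiv[U,y]+\sum_\sigma\pi[y_\sigma,\nu_\sigma]\pmod{\fu_3}.
\]
\end{proposition}
\begin{proof}
Take $(c_\sigma)$ as in Lem.~\ref{lem:gen}(2), and write $\sum_\sigma c_\sigma r_\sigma$ modulo $\fu_3$ in the form \eqref{eq:comm} with $m=1$. We have $\fu=EU\oplus EN\oplus\fk$. By \eqref{eq:proj}, the components of the $y_\sigma$ along $U$ and $N$ can be absorbed into $y$ and $x$. The component of $y$ along $N$ can be absorbed into $x$. Finally, $x$ matters only modulo $\fu_2$. By Lem.~\ref{lem:gen}(1), we obtain
\begin{equation}\label{eq:unknown}
 \sum_\sigma c_\sigma r_\sigma\equiv\Big[sU+\sum_\sigma s_\sigma\pi_0(\nu_\sigma),\,N\Big]+[U,y]+\sum_\sigma\pi[y_\sigma,\nu_\sigma]\pmod{\fu_3},
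\end{equation}
with $s,s_\sigma\in E$, $y\in\fk^\chi$ and $y_\sigma\in\fk$. It suffices to show that $s_\sigma=0$ and $c_\sigma=s$ for all $\sigma$. For then $s\neq0$, and we can divide by $s$.

Let $a\in K^\times$ and $\psi$ satisfy $\psi(a)=0$, and put $k_\sigma:=\wt_\sigma(\psi)$. We evaluate \eqref{eq:unknown} on the $B_e$-representation $W_e$ attached to the lift of $V_a$ in Lem.~\ref{lem:kummer}(2). We have $M(W_e)=(\one(1)\oplus\one)\otimes_EE[\epsilon]$, with a basis $x_1,x_2$ lifting that of Lem.~\ref{lem:kummer}(1). The algebra $\fu$ acts by upper triangular matrices over $E[\epsilon]$, and $\fk$ acts by zero modulo $\epsilon$. As the frame is normalized,
\[
 U=\epsilon\begin{pmatrix}\psi(p)&0\\0&0\end{pmatrix},\qquad
 N=\begin{pmatrix}0&v(a)+\epsilon\,*\\0&0\end{pmatrix},\qquad
 \nu_\sigma=\epsilon\begin{pmatrix}k_\sigma&b_\sigma\\0&0\end{pmatrix}\ \text{ on }M(W_e)_\sigma
\]
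for some $b_\sigma\in E$. By (P2), $\nu_\sigma$ preserves $\Fil_\sigma^0$, which is generated by a lift of $x_2+\sigma(\log a)x_1$. Therefore $b_\sigma=-\sigma(\log a)k_\sigma$.

The elements of $EU+\fk$ act by multiples of $\epsilon$, so the last two terms of \eqref{eq:unknown} act by zero. Moreover $\fu_2$ acts by strictly upper triangular multiples of $\epsilon$, so $\fu_3$ acts by zero. The upper right entries in \eqref{eq:unknown} now give
\[
 -\sum_\sigma c_\sigma\,\sigma(\log a)\,k_\sigma=v(a)\Big(s\,\psi(p)+\sum_\sigma s_\sigma k_\sigma\Big).
\]
First take $a=p$. Then $\psi(p)=0$ and the $k_\sigma$ are arbitrary, so all the $s_\sigma$ vanish. Next take $a=p(1+p)$. Then $\psi(p)=-\log(1+p)\sum_\sigma k_\sigma$ and the $k_\sigma$ are again arbitrary. Since $\log(1+p)\neq0$, we get $c_\sigma=s$ for all $\sigma$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
We first construct a normalized frame with $\Delta=0$. Suppose we have a normalized frame with $\Delta\in\fu_{m+1}$. For $m=1$, this is given by Lem.~\ref{lem:norm} and Prop.~\ref{prop:quad}. Write $\Delta$ modulo $\fu_{m+2}$ in the form \eqref{eq:comm}, using Prop.~\ref{prop:quad} (with $x=0$) if $m=1$, and Lem.~\ref{lem:comm} if $m\geq2$. In both cases $x\in\fu_2$ and $y,y_\sigma\in\fk$. Hence
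\[
 U':=U+x,\qquad N':=N+y,\qquad j'_\sigma:=\exp(-\lambda_\sigma y_\sigma)\circ j_\sigma
\]
is a frame, and it is normalized by Lem.~\ref{lem:norm}. We have $[x,y]\in\fu_{m+2}$ and $\fu_{2m+1}\subset\fu_{m+2}$. So, modulo $\fu_{m+2}$,
\[
 [U',N']\equiv[U,N]+[x,N]+[U,y],\qquad r'_\sigma\equiv r_\sigma-\pi[y_\sigma,\nu_\sigma].
\]
Thus $\Delta'\in\fu_{m+2}$. The corrections at step $m$ lie in $\fu_m\cap\fk$, and those made to $U$ lie in $\fu_2$. So the process converges to a normalized frame with $\Delta=0$.

This frame defines an exact faithful tensor functor $\bD:\cC\to\cM$ with properties (1), (2) and (3). We show that it is full. A morphism $\bD(W_e)\to\bD(W'_e)$ is an $H$-equivariant map $\omega(W_e)\to\omega(W'_e)$ commuting with $U$, $N$ and the $\nu_\sigma$. The elements of $\fu$ that commute with it form a closed $H$-stable subalgebra, which is $\fu$ by Lem.~\ref{lem:gen}(1). So the map is $G$-equivariant.

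Being exact and fully faithful, $\bD$ induces injections $\Ext^1_{\cC}(\one,W_e)\to\Ext^1_{\cM}(\one,\bD(W_e))$. They are bijective, since the two sides have the same finite dimension by Prop.~\ref{prop:eulerC} and Prop.~\ref{prop:eulerM}. In both categories $\Ext^1(X,Y)=\Ext^1(\one,X^\vee\otimes Y)$, so the essential image of $\bD$ is stable under extensions. It contains $\cS$, and every object of $\cM$ is a successive extension of objects of $\cS$. Hence $\bD$ is an equivalence. \qed

\section{$\cL$-invariants and families}\label{sec:3}
In this section, we apply Thm.~\ref{thm:main} to deformations. Let $W$ be an $E$-$B$-pair of rank $n$ with $W_e\in\cC$, and let $M\in\cS$ be the object underlying $\bD(W_e)$. Fix an increasing filtration $W_{e,\bullet}$ of $W_e$ by subobjects, possibly trivial, and let $M_\bullet$ be the corresponding filtration of $M$. A \emph{filtered deformation} of $W$ over $A$ is an $A$-$B$-pair $W_A$ deforming $W$, together with a filtration of $W_{A,e}$ by $A$-stable subobjects which lifts $W_{e,\bullet}$ and whose graded pieces are free over $B_e\otimes_{\Q_p}A$. We impose no compatibility between this filtration and the lattice.

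\subsection{Equations for deformation spaces}
Let $\tg_\sigma$ be the smooth variety of pairs $(\nu_\sigma,\Fil_\sigma)$, where $\Fil_\sigma$ is a filtration of $M_\sigma$ of the same type as the Hodge filtration of $W$, and $\nu_\sigma$ is an endomorphism preserving it. Let
\[
 Z\subset\End_{\cS}(M)\times\Hom_{\cS}(M(1),M)\times\prod_{\sigma\in\Sigma}\tg_\sigma
\]
be the closed subscheme on which \eqref{eq:star} holds and $U$, $N$, $\nu_\sigma$ preserve $M_\bullet$. The $B$-pair $W$ gives a point $w\in Z(E)$. The smooth algebraic group $P:=\Aut_{\cS}(M,M_\bullet)$ acts on $Z$.

\begin{theorem}\label{thm:def}
The groupoid of filtered deformations of $W$ over $A$ is equivalent, functorially in $A$, to the quotient groupoid of the set of lifts of $w$ to $Z(A)$ by the kernel of $P(A)\to P(E)$.
\end{theorem}
\begin{proof}
Call an object $X$ of $\cC$ or $\cM$ with an action of $A$ \emph{flat} if $\rk X=\dim_EA\cdot\rk(X/\fm_AX)$. By Nakayama's lemma, this means in $\cC$ that $X$ is free over $B_e\otimes_{\Q_p}A$, and in $\cM$ that the $X_\sigma$ are free over $A$. The equivalence $\bD$ preserves ranks, hence flatness. It also commutes with base change and with tensor operations over $A$, as these are defined by cokernels.

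By (P2), filtered deformations therefore correspond to the following data: a flat lift $M_A$ of $\bD(W_e)$ in $\cM$, a lift $M_{A,\bullet}$ of $M_\bullet$ with flat graded pieces, and $\nu_\sigma$-stable lifts of the Hodge filtrations with free graded pieces.

As $\cS$ is semi-simple, we can split $M_\bullet$ in $\cS$ and lift the $i$-th summand to $M_{A,i}$. By Nakayama's lemma and flatness, this gives an isomorphism $(M,M_\bullet)\otimes_EA\cong(M_A,M_{A,\bullet})$ in $\cS$ lifting the identity. It is unique up to the kernel of $P(A)\to P(E)$, and it turns the above data into a lift of $w$ to $Z(A)$.

Conversely, such a lift makes $M\otimes_EA$ an object of $\cM$. The nilpotence condition holds because the graded pieces of the $\fm_A$-adic filtration are sums of copies of $\bD(W_e)$.
\end{proof}

\begin{corollary}\label{cor:ring}
Take the trivial filtration $W_{e,\bullet}$, and put $r:=\dim_E\End_{\cS}(M)$.

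(1) Suppose $W$ comes from a Galois representation over $E$, and let $R^\square$ be its framed deformation ring. Then
\[
 R^\square[[X_1,\dots,X_r]]\cong\widehat{\mathcal O}_{Z,w}[[Y_1,\dots,Y_{n^2}]].
\]

(2) The projection $Z\to\prod_\sigma\tg_\sigma$ is flat.
\end{corollary}
\begin{proof}
(1) A Galois representation and its $B$-pair have the same deformations \cite[\S2]{Nak2}. Consider the deformations equipped both with a basis of the representation and with a trivialization of $M_A$, lifting the given ones. This functor is a torsor over $\operatorname{Spf}R^\square$ under the formal group of $P$. It is also a torsor over the completion of $Z$ at $w$ under the formal group of $\GL_n$. These groups are smooth, of dimensions $r$ and $n^2$.

(2) The projection is a base change of the map $\mu:(U,N)\mapsto[U,N]$ to $\Hom_{\cS}(M(1),M)$. We apply to $\mu$ the usual dimension count for Weil-Deligne representations. Over $\overline E$, the space $\Hom_{\cS}(M(1),M)$ parametrizes representations of a union of quivers of type $A$, since the twists of a simple object are pairwise non-isomorphic. So $P$ has finitely many orbits on it. The $U$ commuting with a given $N$ form the Lie algebra of its stabilizer. Hence $\mu^{-1}(0)$ has dimension $r$. As $\mu$ is homogeneous, all its fibres have dimension at most $r$. This is the difference of the dimensions of its smooth source and target, so $\mu$ is flat.
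\end{proof}

Part (2) says that the local model map $D_{\pdR}$ is flat on the deformation space of $W$. Wu proved flatness of this map for $\GL_2(\Q_p)$, and expects it in general \cite[\S1.4]{Wu}.

\begin{example}
Let $W$ come from $E(1)\oplus E$. Write $U=\operatorname{diag}(u_1,u_2)$ and $Nx_2=yx_1$, and let $x_2+\ell_\sigma x_1$ span $\Fil^0_\sigma$. In the basis $x_1$, $x_2+\ell_\sigma x_1$, write $\nu_\sigma=\left(\begin{smallmatrix}k_{1,\sigma}&0\\c_\sigma&k_{2,\sigma}\end{smallmatrix}\right)$. Then \eqref{eq:star} reads
\[
 y\,(u_1-u_2)+\sum_{\sigma\in\Sigma}\ell_\sigma\,(k_{1,\sigma}-k_{2,\sigma}+\ell_\sigma c_\sigma)=0.
\]
The point $w$ is the origin. There is no first order relation at $w$, but the equation still describes the singularity of the deformation ring. Differentiating instead at the point attached to $V_a$, along the trianguline locus $c_\sigma=0$, gives the formula of Greenberg and Stevens.
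\end{example}

\subsection{First order formulas}\label{sec:first}
Suppose now that $W$ is de Rham. Then $(M,U,N)$ is given by $D^{K'}_{\st}(W)$, and $M_\sigma=D_{\dR}(W)_\sigma$. Let $\widetilde W$ be a filtered deformation over $E[\epsilon]$. Its Fontaine operators have the form $\epsilon\dot\nu_\sigma$, with $\dot\nu_\sigma\in\End_E(M_\sigma)$.

By Thm.~\ref{thm:main}, the deformations of a rank one object of $\cC$ are classified by the scalars $U$ and $\nu_\sigma$, and each is the twist by a unique additive character. So there are unique additive characters $\psi_i$ such that $\det\gr_i\widetilde W_e$ is the twist of $\det\gr_iW_e$ by $1+\epsilon\psi_i$. Neither $\dot\nu_\sigma$ nor $\psi_i$ depends on the choice of $\bD$.

\begin{theorem}\label{thm:first}
We have $\wt_\sigma(\psi_i)=\tr(\dot\nu_\sigma\,|\,\gr_iM_\sigma)$. A tuple $((u_i)_i,(\dot\nu_\sigma)_\sigma)$ comes from a filtered deformation, with $u_i=\psi_i(p)$, if and only if the following conditions hold.
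\begin{enumerate}
\item Each $\dot\nu_\sigma$ preserves $M_{\bullet,\sigma}$ and the Hodge filtration.
\item There are $\dot U\in\End_{\cS}(M)$ and $\dot N\in\Hom_{\cS}(M(1),M)$ preserving $M_\bullet$, such that $\tr(\dot U\,|\,\gr_iM)=u_i$ for all $i$ and
\[
 [\dot U,N]+[U,\dot N]=\sum_{\sigma\in\Sigma}\res_\sigma(\dot\nu_\sigma).
\]
\end{enumerate}
In that case, the deformation can be chosen so that its graded pieces, with the induced lattices, are $E[\epsilon]$-$B$-pairs.
\end{theorem}
\begin{proof}
By Thm.~\ref{thm:def}, a filtered deformation is given by a point
$\big(U+\epsilon\dot U,\ N+\epsilon\dot N,\ (\epsilon\dot\nu_\sigma,\widetilde{\Fil}_\sigma)_\sigma\big)$
of $Z$. These $\dot\nu_\sigma$ agree with the ones defined above, because $\iota_\sigma$ is functorial and is the usual comparison isomorphism on $\epsilon\widetilde W_e$ and on $\widetilde W_e/\epsilon$. The operator $\epsilon\dot\nu_\sigma$ preserves $\widetilde{\Fil}_\sigma$ if and only if $\dot\nu_\sigma$ preserves the Hodge filtration. The coefficient of $\epsilon$ in \eqref{eq:star} is the equation in (2). The operators act on a determinant by their traces, so Thm.~\ref{thm:main}(3) gives the stated values of $\psi_i(p)$ and $\wt_\sigma(\psi_i)$. This proves the equivalence.

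For the last assertion, take $\widetilde{\Fil}_\sigma=\Fil_\sigma\otimes_EE[\epsilon]$. The filtrations induced on the graded pieces of $M_{\bullet,\sigma}\otimes_EE[\epsilon]$ are then constant, and (P2) applies.
\end{proof}

\begin{proof}[Proof of Thm.~\ref{thm:explicit}]
It suffices to test the identities on each tangent vector at $z$. We apply Thm.~\ref{thm:first} to the $B$-pair of $V_z$, with $K'=K$. A tangent vector gives a filtered deformation. The values on it of $\dd\log\delta_i(p)$, $\dd\wt_\sigma(\delta_i)$ and $\nu_\sigma$ are $u_i$, $\wt_\sigma(\psi_i)$ and $\dot\nu_\sigma$.

As the $\alpha_i$ are distinct, $U=0$ and $M$ is a sum of pairwise non-isomorphic objects of rank one. The twist of the $j$-th summand is isomorphic to the $i$-th exactly when $\alpha_j=q\alpha_i$. The special pairs form disjoint chains, so a basis $(e_i)$ as in the introduction exists. The matrices $\bL_\sigma$ exist because any two filtrations of a vector space are split by a common basis.

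Condition (1) of Thm.~\ref{thm:first} says that $\theta_\sigma=\bL_\sigma^{-1}\dot\nu_\sigma\bL_\sigma$ is upper triangular, and that $\theta_{\sigma,kl}=0$ when $h_{\sigma,k}<h_{\sigma,l}$. Its diagonal entries are the $\wt_\sigma(\psi_k)$. The algebra $\End_{\cS}(M)$ consists of the diagonal matrices over $E$, so $\dot U=\operatorname{diag}(u_i)$. For upper triangular $\dot\nu_\sigma$, we have $\res_\sigma(\dot\nu_\sigma)=\sum\dot\nu_{\sigma,ij}T_{ij}$, summed over the special pairs. Condition (2) is therefore equivalent to
\[
 n_{ij}(u_i-u_j)=\sum_{\sigma}\dot\nu_{\sigma,ij}=\sum_\sigma(\bL_\sigma\theta_\sigma\bL_\sigma^{-1})_{ij}
\]
for all special pairs $(i,j)$. This is the required formula.

Conversely, by the last assertion of Thm.~\ref{thm:first}, every solution comes from a trianguline $E[\epsilon]$-$B$-pair. It deforms the $B$-pair of $V_z$, so it comes from a Galois representation.
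\end{proof}

\begin{proof}[Proof of Cor.~\ref{cor:two}]
Here $n_{12}=1$. For $\sigma\in S_n$, the Hodge line is spanned by a vector $e_2+\cL_\sigma e_1$, so $\bL_\sigma=\left(\begin{smallmatrix}1&\cL_\sigma\\0&1\end{smallmatrix}\right)$ and $\theta_\sigma$ is diagonal. The term of index $\sigma$ in Thm.~\ref{thm:explicit} is then $-\cL_\sigma\,\dd\wt_\sigma(\delta_1\delta_2^{-1})$. For $\sigma\in S_c$, we can take $\bL_\sigma=1$, and the term is $\nu_{\sigma,12}$.

It remains to compare $\cL_\sigma$ with the invariant of \cite[\S1.3.2]{Ding}. There one twists $V_z$ and changes the lattice, keeping the Hodge lines at $S_n$, to get a class $X\in H^1(\Gal_K,E(1))$. The invariant is $\langle X,\sigma\circ\log\rangle/\langle X,v\rangle$. For the Kummer class of $a$, the two cup products are $\sigma(\log a)$ and $v(a)$, up to a common sign. By Lem.~\ref{lem:kummer}(1) and linearity in $X$, their ratio is $\cL_\sigma$.
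\end{proof}

\begin{remark}
(1) In the situation of Thm.~\ref{thm:explicit}, consider a filtered deformation over any $A$, with parameters $\delta_{i,z}\exp(\psi_i)$. Then $U=\operatorname{diag}(\psi_i(p))$ by Thm.~\ref{thm:main}(3). So the formula
$n_{ij}\,(\psi_i(p)-\psi_j(p))=\sum_\sigma\nu_{\sigma,ij}$
holds exactly in $A$, where $n_{ij}\in A$ are now the entries of the deformed operator $N$.

(2) At a critical point of an eigenvariety, the triangulation may extend to a tangent vector only after inverting $t$. In \cite[\S4.3, Critical case (2)]{Ding} this is handled by modifying the deformation. Cor.~\ref{cor:two} applies to such tangent vectors directly.
\end{remark}

\end{document}
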